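# The maximal development of nearly simple waves for symmetric hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the maximal globally hyperbolic development (MGHD), in any time slab, of data close to a simple plane wave of the fastest family of a symmetric hyperbolic system. No non-degeneracy assumption is needed, and $H^5$ data suffice in two and three dimensions. As a consequence, an open set of shock-forming data for the 3D Euler equations on $\mathbb T^3$, with vorticity and entropy and without symmetry, has a unique entire MGHD.

## 1. Introduction

### Previous results

Shkoller and Vicol [SV] constructed the MGHD in a time slab for the 2D isentropic polytropic Euler equations. Their data lie in $H^7$, and the initial slope has a non-degenerate minimum. The boundary consists of a pre-shock, a singular set and a Cauchy horizon. They approach the horizon through $\delta$-approximate characteristic surfaces, with a smallness threshold depending on $\delta$.

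The strongest result I know without symmetry is due to Abbrescia and Speck [AS1, AS2], building on [Ch, LS]. They treat 3D Euler flow with vorticity and entropy near simple plane waves. They construct a bounded portion of the singular boundary and of the Cauchy horizon, assuming transversal convexity and high regularity (about 25 derivatives in [AS1]).

MGHDs need not be unique [ERS]. Existence and uniqueness of an entire shock-forming MGHD is known for a 1D model [ABSS] and for spherically symmetric Euler flow [ASY]. Without symmetry it is stated as an open problem in [ABSS, AS2]. For general systems, the MGHD near a non-degenerate first singularity is known in one dimension [ACG]. In several dimensions, [Sp] proves shock formation for a transport equation coupled to a symmetric hyperbolic subsystem.

### Setting

Let $d,N\ge2$ and $(x,y)\in\mathbb R\times\mathbb R^{d-1}$. Consider
$$A^0(u)\partial_tu+A^x(u)\partial_xu+A^a(u)\partial_au=0.\tag{1}$$
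The $N\times N$ matrices are smooth and symmetric on an open set of states, and $A^0>0$. The index $a$ runs over the $y$ variables, $\alpha$ over $(t,y)$, and $\mu$ over all variables. Put $A(u,\xi)=\xi_\mu A^\mu(u)$.

The *causal vectors* at $u$ are the vectors $(\operatorname{tr}A^\mu(u)Z)_\mu$ with $Z\ge0$ a symmetric matrix. For the Euler equations they form the forward sound cone. A *causal curve* is a Lipschitz curve, parametrized by $t$, with causal velocity.

A *development* of $u_0$ in $[0,T)\times\mathbb R^d$ is a triple $(\Omega,\iota,u)$ with these properties:

- $\Omega$ is Hausdorff, and $\iota:\Omega\to[0,T)\times\mathbb R^d$ is a local homeomorphism that is bijective over $\{t=0\}$.
- In the charts given by $\iota$, $u$ is a $C^1$ solution of (1) with data $u_0$.
- Every past-inextendible causal curve reaches $t=0$.

It is *embedded* if $\iota$ is injective. Embedded developments are the usual globally hyperbolic developments.

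Let $\lambda(u,p)$ be the largest eigenvalue of $A^x-p_aA^a$ relative to $A^0$, and set
$$M(u,p)=\lambda A^0+p_aA^a-A^x\ge0 .$$
Let $\lambda_-(u)$ be the smallest eigenvalue of $A^x$ relative to $A^0$. Throughout, $K$ is a compact set of states on which $\lambda(u,0)$ is simple. For uniqueness we also use the condition

**(S)** There is a constant $c_*$ with $\lambda_-(u)<c_*<\lambda(u,0)$ on $K$.

For a gas, (S) says that the $x$-velocity is subsonic in some Galilean frame.

Let $s$ be the least integer greater than $d/2+3$, so $s=5$ for $d=2,3$. Let $\mathcal D(K,\Lambda,\varepsilon)$ be the set of maps $u_0:\mathbb R^d\to K$ with
$$\|u_0\|_{H^s_{ul}}\le\Lambda,\qquad \|\nabla_yu_0\|_\infty+\|M(u_0,0)\partial_xu_0\|_\infty\le\varepsilon .$$
Here $H^s_{ul}$ is the uniformly local Sobolev space. The case $\varepsilon=0$ consists of simple plane waves. Write $\lambda_0=\lambda(u_0,0)$.

We use characteristic coordinates $\Phi(t,X,y)=(t,\phi(t,X,y),y)$, and put $z=(X,y)$, $v=u\circ\Phi$ and $J=\phi_X$. Where $J>0$, (1) and the eikonal equation become
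$$E:=JA^\alpha v_\alpha-(\phi_\alpha A^\alpha-A^x)v_X=0,\qquad E_\lambda:=\phi_t-\lambda(v,\phi_y)=0,\tag{2}$$
with $(v,\phi)=(u_0,X)$ at $t=0$. Put
$$f=(v,\phi-X),\qquad \bar f=(u_0,t\lambda_0).$$
Given a function $\tau(z)$, put $D=\{0\le t<\tau(z)\}$, $w=\tau-t$, and
$$\|F\|_w=\sup_{z_0}\|w^{3/4}F\|_{L^2(D\cap\{|z-z_0|<1\})},\qquad \|F\|_{w,k}=\sum_{|\gamma|\le k}\|\partial^\gamma F\|_w .$$
The derivatives are taken in all of $(t,X,y)$.

### Results

**Theorem 1.** Given $K$ and $\Lambda,T,\theta>0$, there is $\varepsilon>0$ with the following property. For every $u_0\in\mathcal D(K,\Lambda,\varepsilon)$ there are a Lipschitz function $\tau:\mathbb R^d\to(0,T]$ and a solution of (2) on $\overline D$, with $J>0$ in $D$, such that:

**(a) Regularity.** We have $\|f-\bar f\|_{C^2(D)}\le\theta$ and $|\nabla_y\tau|\le\theta$. If $u_0\in H^k_{ul}$ with $k\ge s$, then
$$\|f\|_{w,k}+\|f\|_{C^{k-s+2,1/8}(\overline D)}\le C(k,\|u_0\|_{H^k_{ul}}).$$

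**(b) Maximality.** $(D,\Phi,v)$ is a development. For every development $(\Omega,\iota,u)$ of $u_0$ in the slab there is a continuous $j:\Omega\to D$ with $\Phi\circ j=\iota$ and $v\circ j=u$.

**(c) Boundary.** Split $\partial^+D=\{t=\tau(z)<T\}$ into the singular set $\mathcal S$, where $J=0$, and the horizon $\mathcal H$, where $J>0$. On $\mathcal S$ we have $v_X\neq0$, so $\partial_xu=v_X/J$ blows up there. Every point of $\mathcal H$ ends a causal curve that lies in $\partial^+D$ and starts on the pre-shock set $\mathcal P=\mathcal S\cap\{J_X=0\}$. If $\inf(1+T\partial_x\lambda_0)<-\theta$, then $\mathcal S\ne\emptyset$.

**(d) Uniqueness.** If (S) holds, then $\Phi$ is injective on $D$, and every embedded development in the slab is a restriction of the solution on $\Phi(D)$.

**Theorem 2 (the entire MGHD).** Assume (S), and let $\Lambda,\ell,c_2>0$. There are $\varepsilon,T_1>0$ with the following property. Suppose $u_0\in\mathcal D(K,\Lambda,\varepsilon)$ and every segment $[x,x+\ell]\times\{y\}$ contains a point where $\partial_x\lambda_0\le-c_2$. Then $u_0$ has an embedded development in $[0,\infty)\times\mathbb R^d$ of which every other embedded development is a restriction. It lies in $\{t\le T_1\}$, and its whole future boundary is $\Phi(\mathcal S\cup\mathcal H)$.

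In the variables pressure, velocity and entropy, the Euler equations have the form (1) for any equation of state with positive sound speed. Both extreme eigenvalues are simple. Take any smooth periodic simple wave that satisfies (S) and has $\lambda_0$ non-constant. Theorem 2 applies to all data in an $H^5(\mathbb T^3)$-neighbourhood of it. By uniqueness the development is periodic. The symmetry $(t,x,y)\mapsto(-t,-x,-y)$ gives the same conclusion to the past.

**What is new.** Compared with [SV, AS1, AS2]:

1. No convexity or non-degeneracy is assumed, and $T$ is arbitrary. Multiple and infinitely degenerate pre-shocks are allowed.
2. The required regularity is $H^5$ for $d=2,3$.
3. The system and the dimension are arbitrary. Examples include relativistic Euler, and ideal MHD in symmetric form with non-zero transverse magnetic field.
4. Maximality and uniqueness are proved. To my knowledge, Theorem 2 gives the first unique entire shock-forming MGHD for the Euler equations without symmetry.

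Section 8 recovers the regular boundary structure under convexity and checks that the data of [SV] are covered. I do not reproduce the explicit anisotropic bounds of [SV], and I do not treat shock development.

**Borrowed ideas.** System (2) and the good unknown used below are Alinhac's [A1, A2]. Damping by compression goes back to [Ch]. The exponent $3/4$, and a large weight for the non-characteristic components, are adapted from [SV]. The link between domains of determinacy and Hamilton–Jacobi equations is as in [JMR]. Section 7 adapts the Bony–Hörmander argument for propagation of supports.

## 2. Preliminaries

Constants $C,c>0$ depend only on the system and on $K,\Lambda,T,\theta$, unless indicated. The symbol $o(1)$ denotes a quantity tending to $0$ with $\varepsilon$, uniformly over the data class.

After enlarging $K$ slightly and doubling $\varepsilon$, the class contains all fine mollifications of $u_0$. Fix a compact neighbourhood $\mathcal K$ of $K\times\{0\}$ on which $\lambda$ is simple, and write $\omega=(v,\phi_y)$. Decrease $\theta\le1$ so that, on $\mathcal K$,
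$$0.9A^0\le A^0-p_aA^a\le1.1A^0\qquad\text{for }|p|\le\theta .$$

Let $r(\omega)$ span $\ker M$, with $\langle A^0r,r\rangle=1$. Its sign is chosen locally and never matters. The seminorm $|V|_M=\langle MV,V\rangle^{1/2}$ is comparable to the distance from $V$ to $\mathbb Rr$. For $Y\in\mathbb R^N$ let $d_Y$ be the derivative in the state variable along $Y$, and put $M_Y=\phi_\alpha d_YA^\alpha-d_YA^x$.

Let $f$ solve (2) with $J>0$. Differentiating $Mr=0$ gives
$$\lambda_uY=-\langle M_Yr,r\rangle,\qquad L:=\partial_t-\lambda_{p_a}\partial_a=\langle A^\alpha r,r\rangle\partial_\alpha .$$
The first equation of (2) reads $Mv_X=JA^\alpha v_\alpha$. Together with $\partial_XE_\lambda=0$, this gives
$$v_X\in\mathbb Rr+O(J),\qquad E_r:=\langle r,A^\alpha v_\alpha\rangle=0,\qquad LJ=\lambda_uv_X .\tag{3}$$
Implicit constants here and in (5) depend on a $C^2$ bound for $f$.

**Linearization.** Define
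$$PV=JA^\alpha\partial_\alpha V-M\partial_XV+J(d_VA^\alpha)v_\alpha-M_Vv_X .$$
For a variation $\dot f=(\dot v,\dot\phi)$, put $m=\dot\phi/J$ and $V=\dot v-mv_X$. With primes denoting linearizations,
$$\begin{gathered}E'[\dot f]=PV,\qquad E_\lambda'[\dot f]=JLm-\lambda_uV,\\ \langle r,PV\rangle=JE_r'[\dot f]-\langle r,A^0v_X\rangle E_\lambda'[\dot f].\end{gathered}\tag{4}$$
The first identity holds because $E'[(mv_X,mJ)]=\partial_X(mE)=0$. The second follows from (3). The third is the linearization of $\langle r,E\rangle=JE_r-\langle r,A^0v_X\rangle E_\lambda$, which holds for arbitrary $f$.

**Energy identity.** Let $\mathcal F[V]$ be the vector field with components $\mathcal F^\alpha=J\langle A^\alpha V,V\rangle$ and $\mathcal F^X=-|V|_M^2$. Since $\partial_\alpha(JA^\alpha)-\partial_XM=J\,d_{v_\alpha}A^\alpha-M_{v_X}$,
$$\operatorname{div}\mathcal F[V]=2\langle PV,V\rangle-\langle M_{v_X}V,V\rangle+2\langle M_Vv_X,V\rangle+O(J|V|^2).$$
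By (3), $\langle M_{v_X}r,r\rangle=-LJ$ and $\langle M_rv_X,r\rangle=-LJ+O(J)$. Therefore
$$\operatorname{div}\mathcal F[V]=2\langle PV,V\rangle-(LJ)\langle A^0V,V\rangle+O(J|V|^2+|V||V|_M).\tag{5}$$

We also have $\mathcal F[V]\cdot\nabla w=-\langle BV,V\rangle$, where
$$B=J(A^0-\tau_aA^a)+\tau_XM .$$
Put $\Theta(\omega,p)=\min\{\langle(A^0-p_aA^a)e,e\rangle:\langle Me,e\rangle=1\}$. If $J\ge0$ and $|\tau_y|\le\theta$, then
$$B\ge0\iff\tau_X\ge-J\,\Theta(\omega,\tau_y).\tag{6}$$
Both $\Theta$ and its minimizers are bounded in terms of $\mathcal K$ alone.

**The initial slab.** "Smooth" will mean that all derivatives are bounded. For smooth data in our class, Kato's local theory in $H^s_{ul}$ [K] and the method of characteristics give a smooth solution of (2) on $[0,t_0]\times\mathbb R^d$. It satisfies $\omega\in\mathcal K$, $J>1/2$ and $\|f\|_{C^{2,1/16}}\le\Lambda_1$. The constants $t_0<T$ and $\Lambda_1$ are uniform, since $H^s_{ul}\subset C^3$. We also arrange that $1+t\partial_x\lambda_0\ge3/4$ for $t\le t_0$, and that $\Lambda_1\ge1+\|\bar f\|_{C^{2,1/16}([0,T]\times\mathbb R^d)}$.

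## 3. The causal future of the set where $J$ is small

In this section $f$ need not solve (2). Call $f$ *$\eta$-close* on $[0,T']\times\mathbb R^d$ if it is continuous and $\|f-\bar f\|_{C^2}\le\eta$ on each of finitely many closed time slabs covering this set.

Interpolation gives $\|\nabla_y\bar f\|_{C^1}=o(1)$. Let $\eta$ be small, and let $\varepsilon$ be small depending on $\eta$. Then an $\eta$-close $f$ has $\omega$ well inside $\mathcal K$ and $J>1/2$ for $t\le t_0$. It also satisfies $|\nabla(\omega,J)|\le C$ and $|\nabla_y(\omega,J)|\le C\eta$. Moreover, with $c_0=1/(4T)$,
$$J_t\le-c_0\quad\text{and}\quad|LJ-J_t|\le c_0/10\qquad\text{wherever }J\le1/2.\tag{7}$$
Indeed, $J\le1/2$ forces $\partial_x\lambda_0\le-1/(3T)$.

Fix $\delta\in(0,1/4]$. Differentiating $J$ along a segment gives
$$J(t,z)\le\delta,\quad t'-t\ge C\big(|X'-X|+\eta|y'-y|\big)\quad\Longrightarrow\quad J(t',z')\le\delta.\tag{8}$$

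Choose $R\ge2N/\operatorname{tr}M$ on $\mathcal K$, so large that the minimizers defining $\Theta$ satisfy $|e|^2\le R$. Let
$$\mathcal Z(\omega)=\{Z\ge0:\operatorname{tr}MZ=1,\ \operatorname{tr}Z\le R\}.$$
A *ray* is a Lipschitz curve, with parameter $\sigma$, such that
$$\dot X=-1,\qquad(\dot t,\dot y)=\big(J_+\operatorname{tr}A^\alpha Z\big)_\alpha,\qquad Z(\sigma)\in\mathcal Z(\omega)\text{ measurable}.$$
If $f$ solves (2) and $J>0$, then $\dot\phi=J\operatorname{tr}A^xZ$, so rays are reparametrized causal curves. We need three facts.

- *Bounded length.* A ray on which $J\ge0$ has parameter length at most a constant $\ell_0$. This is because $|\dot\phi|\le CJ\le C\dot t$ and $|\phi-X|\le C$.
- *Compactness.* Uniform limits of rays are rays, by weak-$*$ compactness of the controls $Z$.
- *Transfer of controls.* There is a Lipschitz map $\pi(\omega,Z)\in\mathcal Z(\omega)$, defined for $Z\ge0$ with $\operatorname{tr}Z\le R$, which is the identity on $\mathcal Z(\omega)$. To construct it, let $Z_c=I/\operatorname{tr}M$. Add $(1-\operatorname{tr}MZ)_+Z_c$ to $Z$, divide by $\max(1,\operatorname{tr}MZ)$, and move towards $Z_c$ until the trace is at most $R$.

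Call a point *shadowed* if it ends a ray, possibly of length zero, that starts in $\{J\le\delta\}$. We may shorten the ray so that $J>\delta$ after its start. Hence the shadowed set is closed.

**Lemma 3.** There are $\eta\in(0,\theta]$ and $\Lambda_0\ge1$, independent of $\delta$ and of $T'\in[t_0,T]$, with the following property. If $f$ is $\eta$-close, the unshadowed points with $t<T'$ form a set $D=\{0\le t<\tau\}$, where
$$t_0\le\tau\le T,\qquad \operatorname{Lip}\tau\le\Lambda_0,\qquad|\tau_y|\le\theta,\qquad B(\tau(z),z)\ge0\ \text{ for a.e. }z.\tag{9}$$
Every point with $t=\tau<T'$ ends a ray in $\overline D$ that starts in $\{J=\delta\}$.

*Proof.* Suppose $(t,X,y)$ is shadowed by a ray with control $Z$. Let $t<t'\le T'$ and $\theta|y'-y|\le t'-t$. Solve backwards from $(t',X,y')$ with control $\pi(\omega,Z(\sigma))$.

Let $a$ be the difference of the times along the two rays, and let $b$ be the distance between their $y$ components. Then $|\dot a|+|\dot b|\le C(|a|+\eta b)$. So $\zeta=b/a$ satisfies
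$$|\dot\zeta|\le C(1+\zeta)(1+\eta\zeta).$$
As long as $\eta\zeta\le1$, $a$ stays positive and $1+\zeta\le(1+1/\theta)e^{2C\ell_0}$. For small $\eta$ this persists to the start of the ray, where (8) applies. Thus $(t',X,y')$ is shadowed. It follows that $D$ is a subgraph with $|\tau_y|\le\theta$. Also $\tau\ge t_0$, because $t$ is nondecreasing along rays.

Let $q=(\tau(z),z)$ with $\tau(z)<T'$, and let $h>0$. Continue a ray from $q$ for length $h$, or until $t=T'$. This gives $\tau(X-h,y)\le\tau(z)+Ch$.

If the ray shadowing $q$ has length at least $h$, following it backwards gives $\tau(X+h,y)\le\tau(z)+Ch$. If it is shorter, (8) at its starting point gives the same bound. So $\tau$ is uniformly Lipschitz.

Suppose $\tau$ is differentiable at $z$. Rays leaving $q$ stay in $\{t\ge\tau\}$, so $\operatorname{tr}BZ\ge0$ for all $Z\in\mathcal Z(\omega(q))$. By the choice of $R$, this is the inequality in (6). On $\{\tau=T'\}$ we have $B=JA^0\ge0$ almost everywhere.

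Finally, backward rays from points of $D$ stay in $D$. Transfer the control of the ray shadowing $q$ to points just below $q$, and pass to the limit. This shows that the ray lies in $\overline D$, where $J\ge\delta$. ∎

The constants $\eta$ and $\Lambda_0$ are now fixed.

## 4. The linear estimate

Call $(\tau,f)$ *admissible* if $f$ solves (2) in $D$, conditions (7) and (9) hold, and
$$J>0\text{ in }D,\qquad\omega\in\mathcal K,\qquad\|f\|_{C^{2,1/16}(D)}\le\Lambda_1 .$$
The top of $D$ may be characteristic. The next lemma shows that compression gives coercivity just below it.

**Lemma 4.** For an admissible pair, $w\le CJ$. Moreover, almost everywhere in $D$,
$$B\ge-Cw(JI+M),\qquad \tfrac32w^{-1}B+(LJ)A^0\ge cI-C(JI+M).\tag{10}$$

*Proof.* If $J(t,z)\le1/2$, then $J_t\le-c_0$ on $[t,\tau(z)]$, so $J\ge c_0w$. Otherwise $w\le T\le2TJ$.

For fixed $z$, the matrix $\partial_tB$ is $C^{1/16}$ in $t$. Also $\langle(\partial_tM)r,r\rangle=0$, since $Mr=0$. Integrating down from $B(\tau(z),z)\ge0$ gives
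$$w^{-1}\langle BV,V\rangle\ge-J_t\langle(A^0-\tau_aA^a)V,V\rangle-CJ^{1/16}|V|^2-C|V||V|_M .$$
Where $J>1/2$, this already gives (10).

Where $J\le1/2$, the first term on the right is at least $0.9|J_t|\langle A^0V,V\rangle$, and $LJ\ge-1.1|J_t|$. Since $\frac32\cdot0.9>1.1$ and $|J_t|\ge c_0$, Young's inequality gives (10). ∎

**Lemma 5.** For an admissible pair, a causal curve followed backwards from a point of $D$ stays in a compact subset of $D$. In particular, $(D,\Phi,v)$ is a development.

*Proof.* Along a causal curve, $J\,dX/dt=-\operatorname{tr}MZ\le0$, where $\operatorname{tr}A^0Z=1$. The variables $\phi$ and $y$ move at bounded speed, and $|\phi-X|\le C$. So $X$ has total variation at most $C$.

For differentiable $\tau$, (10) gives
$$\frac{dw}{dt}=-J^{-1}\operatorname{tr}BZ\le Cw\Big(1+\Big|\frac{dX}{dt}\Big|\Big).$$
For Lipschitz $\tau$, mollify it. Since $B$ is affine in $\nabla\tau$ with continuous coefficients, the error tends to zero uniformly on compact subsets of $D$. Gronwall's inequality gives $w(t_2)\le Cw(t_1)$ for $t_1<t_2$. ∎

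**Lemma 6.** Let $(\tau,f)$ be admissible and let $\Gamma\ge1$. Let $(V,m)$ be a finite family of pairs, bounded in $C^1(D)$, with absolute values taken over the whole family. Suppose
$$\begin{aligned}|PV|&\le\Gamma(|V|+|m|)+Q,\\ |\langle r,PV\rangle|&\le\Gamma(J|V|+J|m|+|V|_M)+Q,\\ |JLm|&\le\Gamma(|V|+J|m|)+Q .\end{aligned}$$
Then
$$\|(V,m)\|_w\le C_\Gamma\big(\|(V,m)|_{t=0}\|_{L^2_{ul}}+\|Q\|_w\big).$$

*Proof.* For $\kappa,\kappa'\ge1$ and $z_0\in\mathbb R^d$, let
$$\rho=w^{3/2}\exp\Big(\kappa(X-\phi)-\kappa't-\sqrt{1+|(\phi,y)-z_0|^2}\Big).$$
We have $\mathcal F[V]\cdot\nabla X=-|V|_M^2$ and $\mathcal F[V]\cdot\nabla\phi=J\langle A^xV,V\rangle$. So (5) and (10) give
$$\rho^{-1}\operatorname{div}(\rho\mathcal F[V])\le-c|V|^2-(\kappa-C)|V|_M^2-(c\kappa'-C\kappa)J|V|^2+2\langle PV,V\rangle .\tag{11}$$

The field $\mathcal F[mr]=Jm^2L$ has divergence $(LJ)m^2+2mJLm+O(Jm^2)$. Also $\langle Br,r\rangle\ge0$ and $LJ\le-c+CJ$. The third hypothesis therefore gives
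$$\rho^{-1}\operatorname{div}(\rho\mathcal F[mr])\le-cm^2-(c\kappa'-C\kappa-C_\Gamma)Jm^2+C_\Gamma(|V|^2+Q^2).\tag{12}$$

Sum over the family. Add to (11) a multiple $\nu=\nu(\Gamma)\le1$ of (12), small enough that the term $C_\Gamma|V|^2$ is absorbed. By the first two hypotheses,
$$\begin{aligned}2|\langle PV,V\rangle|&\le C|\langle r,PV\rangle||V|+C|PV||V|_M\\&\le\tfrac{c\nu}4(|V|^2+m^2)+C_\Gamma\big(|V|_M^2+J|V|^2+Jm^2+Q^2\big).\end{aligned}$$
Choose $\kappa$ large, and then $\kappa'$ large. We obtain
$$\operatorname{div}\big(\rho\mathcal F[V]+\nu\rho\mathcal F[mr]\big)\le\rho\big(-c_\Gamma(|V|^2+m^2)+C_\Gamma Q^2\big).$$
Integrate over $D$. The weight $\rho$ vanishes on the top and is comparable to $w^{3/2}e^{-|z-z_0|}$. Taking the supremum over $z_0$ finishes the proof. ∎

The exponent of $w$ does not depend on $\Gamma$. This is why one weight serves at every order of differentiation.

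## 5. The nonlinear estimate

**Lemma 7.** If $\tau$ satisfies (9), then for smooth functions, for $\sum|\beta_i|\le k$, and for every $\nu>0$,
$$\Big\|\prod_i\partial^{\beta_i}F_i\Big\|_w\le C\sum_i\|F_i\|_{w,k}\prod_{l\ne i}\|F_l\|_\infty ,$$
$$\|F\|_{w,k-1}\le\nu\|F\|_{w,k}+C_\nu\|F\|_\infty,\qquad\|F\|_{C^{0,1/8}(D)}\le C\|F\|_{w,s-2}.$$
The constants in the first two inequalities also depend on $k$.

*Proof.* For $0<h<t_0/2$, consider the domains
$$D_h=\{|z-z_0|<t_0/(10\Lambda_0),\ 0<t<\tau-h\}.$$
They have bounded diameter and are star-shaped with respect to a ball of fixed radius. So the unweighted Moser, interpolation and Sobolev inequalities hold on them uniformly.

Square the Moser and interpolation inequalities, multiply by $h^{1/2}$, and integrate in $h$. This produces the weight $\min(w,t_0/2)^{3/2}$, which is comparable to $w^{3/2}$. The first two claims follow.

Since $s-2\ge(d+1)/2+1$, Sobolev embedding gives
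$$\|F\|_{C^{0,7/8}(D_h)}\le Ch^{-3/4}\|F\|_{w,s-2}.$$
Given two points at small distance $h$, lower both by $h$ in time. At the lowered points, $F$ differs by at most $Ch^{1/8}\|F\|_{w,s-2}$. A dyadic sum bounds the change along each vertical segment by the same quantity. ∎

**Proposition 8.** Let $(\tau,f)$ be admissible and smooth, with $\inf J>0$ and $u_0\in\mathcal D(K,\Lambda,\varepsilon)$. Then, with bounds independent of $\inf J$:

1. $\|f\|_{w,k}+\|f\|_{C^{k-s+2,1/8}(D)}\le C(k,\|u_0\|_{H^k_{ul}})$ for every $k\ge s$.
2. $\|f-\bar f\|_{C^{2,1/16}(D)}=o(1)$.

*Proof of 1.* For $|\gamma|=k$, put $m=\partial^\gamma\phi/J$ and $V=\partial^\gamma v-mv_X$. Over this family,
$$|\partial^kf|\le C(|V|+|m|),\qquad|\partial^k\phi|\le CJ|m| .$$

Each of $E,E_r,E_\lambda$ is a smooth function of $g=(f,\nabla f)$ that vanishes along the solution. Apply $\partial^\gamma$. The terms containing $\partial^\gamma g$ form the linearization at $\partial^\gamma f$. The terms containing $k-1$ derivatives of $g$ have one other factor, $\nabla g$, which is bounded.

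To collect the remaining terms, put $G=\nabla g$ and
$$Q=|\partial^{\le k-1}f|+\sum\prod_{i=1}^{l}|\partial^{\beta_i}G| .$$
The sum is over $l\ge2$, $\sum|\beta_i|=k-l$ and $|\beta_i|\le k-3$. Since $E_\lambda$ contains no derivative of $v$,
$$|E'[\partial^\gamma f]|+|E_r'[\partial^\gamma f]|\le C_k(|\partial^kf|+Q),\qquad|E_\lambda'[\partial^\gamma f]|\le C_k(|\partial^k\phi|+Q).$$
By (4), the hypotheses of Lemma 6 hold with $C_kQ$ in place of $Q$.

At $t=0$ we have $J=1$, so (2) expresses all time derivatives through spatial ones. Moser's inequality bounds the initial norm in terms of $\|u_0\|_{H^k_{ul}}$. Hence
$$\|f\|_{w,k}\le C(k,\|u_0\|_{H^k_{ul}})+C_k\|Q\|_w .$$

It remains to show that $\|Q\|_w\le\nu\|f\|_{w,k}+C_\nu$ for every $\nu>0$. For $\partial^{\le k-1}f$ and for the terms with $l\ge3$, this follows from Lemma 7, because they are controlled by $\|f\|_{w,k-1}$.

For $l=2$, use the $C^{0,1/16}$ bound on $G$. Extension and mollification give $G=G_1+G_2$ with $\|G_1\|_\infty\le\nu$ and $\|G_2\|_{C^k}\le C_\nu$. Then
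$$\|\partial^{\beta_1}G\,\partial^{\beta_2}G\|_w\le C_k\nu\|G\|_{w,k-2}+C_\nu(1+\|G\|_{w,k-3}),$$
and interpolation handles the last term.

Since $\|f\|_{w,k}$ is finite, we can absorb it. The Hölder bound then follows from Lemma 7.

*Proof of 2.* Apply (4) to $\dot f=\partial_af$. Then $PV=0$ and $JLm=\lambda_uV$, and the data are $O(\varepsilon)$. Lemma 6 gives $\|\nabla_yf\|_w\le C\varepsilon$. Interpolating with the $C^{2,1/8}$ bound gives $\|\nabla_yf\|_{C^1}=o(1)$.

Next let $W=v_t$. Differentiating (2) in $t$ gives
$$PW=\phi_{t\alpha}A^\alpha v_X-J_tA^\alpha v_\alpha,\qquad\phi_{tt}=\lambda_uW+\lambda_{p_a}\phi_{ta}.$$
Hence $|PW|\le C|W|+o(1)$.

The identity $E_r=0$ gives $\langle A^0r,W\rangle=o(1)$, so $|W|\le C|W|_M+o(1)$. At $t=0$,
$$A^0W=M\partial_xu_0-A^a\partial_au_0=O(\varepsilon).$$
Lemma 6 with $m=0$ gives $\|W\|_w=o(1)$, and therefore $\|W\|_\infty=o(1)$.

It follows that $v-u_0=o(1)$ and $\phi_t-\lambda_0=o(1)$. Thus $\|f-\bar f\|_\infty=o(1)$, and interpolation proves the claim. ∎

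## 6. Construction of the solution

### Smooth data, with $J$ bounded below

Let $u_0$ be smooth and let $\delta\in(0,1/4]$. A *$\delta$-solution of height $T'$* is a smooth admissible pair with these properties:

- $\tau\le T'$, and $J>\delta$ in $D$.
- Every point with $t=\tau<T'$ ends a ray in $\overline D$ that starts in $\{J=\delta\}$.

The initial slab is a $\delta$-solution of height $t_0$. We show that any height $T'<T$ can be raised to $\min(T'+\Delta,T)$. The step $\Delta>0$ depends on $u_0$ and $\delta$, but not on $T'$.

*Step 1: extension.* Stein's extension operator [St] for the uniformly Lipschitz domain $D$ is bounded on every $W^{k,\infty}$. By interpolation it is also bounded on Hölder spaces. Apply it to $f-\bar f$.

By Proposition 8, if $\varepsilon$ is small, we get an extension $\tilde f$ of $f$ to $[0,T]\times\mathbb R^d$ with $\|\tilde f-\bar f\|_{C^{2,1/16}}\le\eta/2$. This smallness condition on $\varepsilon$ is uniform over the data class and in $\delta,T'$. Every derivative of $\tilde f$ is bounded independently of $T'$.

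*Step 2: a local solution.* Let $(v^1,\phi^1-X)=\tilde f(T',\cdot)$. Choose a smooth function $J^\sharp\ge\delta/8$ of $\phi^1_X$ that equals $\phi^1_X$ wherever $\phi^1_X\ge\delta/4$. By [K], solve the symmetric hyperbolic system
$$A^0U_t+A^aU_a+(J^\sharp)^{-1}(A^x-\phi^1_aA^a)U_X=0,\qquad U(T')=v^1 .$$
Then solve by characteristics the scalar equation
$$J^\sharp(Y,y)Y_t=\lambda\big(U(t,Y,y),\ \phi^1_y(Y,y)+J^\sharp(Y,y)Y_y\big),\qquad Y(T')=X .$$
Both solutions exist for a time independent of $T'$, with derivative bounds independent of $T'$.

Define $f^{\rm loc}$ by $v=U(t,Y,y)$ and $\phi=\phi^1(Y,y)$. Where $J^\sharp=\phi^1_X$, the first equation is (1) in the coordinate $x=\phi^1$, and the second is $E_\lambda=0$. So, for a uniform short time, $f^{\rm loc}$ solves (2) over the set $\{\phi^1_X>\delta/2\}$.

*Step 3: gluing.* Let $\Sigma=\{z:\tau(z)=T'\}$. At each point of $\{T'\}\times\Sigma$, both $\tilde f$ and $f^{\rm loc}$ satisfy (2) to infinite order, with $J\ge\delta$. They agree on $t=T'$, so they have the same Taylor series at these points.

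Let $\chi(z)$ equal $1$ near $\Sigma$, be supported within distance $\Delta$ of $\Sigma$, and satisfy $|\partial^j\chi|\le C_j\Delta^{-j}$. By Taylor's theorem, $\chi(f^{\rm loc}-\tilde f)$ is $O(\Delta)$ in $C^3$ on $T'\le t\le T'+\Delta$. Add it to $\tilde f$ for $t\ge T'$, and call the result $f^*$. For small $\Delta$, $f^*$ is $\eta$-close. Lemma 3 then gives $\tau^*$ and $D^*$.

By Lemma 5, no point of $D$ is shadowed. Every old top point below $T'$ is shadowed. Hence $\min(\tau^*,T')=\tau$.

So $D^*\setminus D$ lies over $\Sigma$, where $f^*=f^{\rm loc}$. Thus $f^*$ is a smooth solution in $D^*$. It satisfies $\|f^*-\bar f\|_{C^{2,1/16}(D^*)}\le\eta/2+O(\Delta)\le1$. Therefore $(\tau^*,f^*)$ is a $\delta$-solution of the larger height.

After finitely many steps we reach height $T$.

### Proof of Theorem 1(a) and (c)

Apply the construction to mollifications of $u_0$, with $\delta\to0$. By (9) and Proposition 8, along a subsequence the functions $\tau$ converge locally uniformly and the extensions of $f$ converge in $C^2_{loc}$.

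The bounds of Proposition 8 pass to the limit. The inequality $w\le CJ$ gives $J>0$ in $D$. The condition $B\ge0$ on the top survives weak-$*$ convergence of $\nabla\tau$. So the limit is admissible, and (a) holds.

By compactness of rays, every $q\in\partial^+D$ ends a ray in $\overline D$ that starts at some $q_0\in\mathcal S$. By Lemma 5 this ray does not meet $D$.

If $q\in\mathcal H$, shorten the ray so that $J>0$ after $q_0$. Along it $J=O(\sigma)$, so $(t,y)$ moves by $O(\sigma^2)$. Hence $0<J=-\sigma J_X(q_0)+o(\sigma)$, which gives $J_X(q_0)\le0$.

Conversely, (6) gives $\tau_X\ge-CJ$. So $q_0+(-Ch^2,h,0)\in\overline D$ for small $h>0$. Since $J\ge0$ there, $J_X(q_0)\ge0$. Thus $q_0\in\mathcal P$.

On $\mathcal S$, (3) and (7) give $\lambda_uv_X=LJ\le-0.9c_0$, so $v_X\ne0$.

Finally, if $1+T\partial_x\lambda_0(z)<-\theta$, then (a) and $J\ge0$ force $\tau(z)<T$. Hence $\mathcal S\neq\emptyset$. ∎

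## 7. Maximality and uniqueness

We use two standard results.

**Local uniqueness.** Let $\psi$ be smooth, with $\psi(q)=0$ and $A(u(q),d\psi(q))>0$. If two $C^1$ solutions agree on $\{\psi<0\}$ near $q$, then they agree near $q$. The same holds at $t=0$ for solutions with equal data. This is the energy inequality in a lens-shaped region.

**Viability** [CLSW, Ch. 4, §2]. Let $\Sigma\subset\mathbb R^n$ be closed. Let $F$ be a bounded continuous set-valued map with nonempty compact convex values. Suppose $\min_{\zeta\in F(q)}\langle\xi,\zeta\rangle\le0$ whenever $q\in\Sigma$ and the open ball with centre $q+\xi$ and radius $|\xi|$ misses $\Sigma$. Then from each point of $\Sigma$ there starts a solution of $\dot q\in F(q)$ that stays in $\Sigma$. Multiplying $F$ by a cutoff gives the local version.

### Proof of Theorem 1(b)

Lemma 5 shows that $(D,\Phi,v)$ is a development. Let $(\Omega,\iota,u)$ be another one.

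A *past set* is an open subset of $\Omega$ that contains every causal curve ending in it. A *lift* on it is a continuous map $j$ into $D$ with $\Phi\circ j=\iota$ and $v\circ j=u$.

Two lifts agree at $t=0$. Since $\Phi$ is a local homeomorphism, they agree along causal curves, and hence on their common domain. So there is a largest past set $\Omega_1$ with a lift $j$. By local uniqueness in small lenses, $\Omega_1$ contains $\{t=0\}$.

**Claim.** Let $q\in\Omega$ with $t(q)>0$. Let $\psi$ be smooth near $q$, with $\psi(q)=0$ and $A(u(q),d\psi(q))>0$. If $\{\psi<0\}\subset\Omega_1$ near $q$, then $q\in\Omega_1$.

To prove this, identify a neighbourhood of $q$ with its image under $\iota$. Take $q_n\to q$ with $\psi(q_n)<0$. Since $\phi-X$ is bounded, a subsequence of $j(q_n)$ converges to some $\hat q\in\overline D$. Since $\partial_xu(q_n)$ is bounded, $\hat q\notin\mathcal S$, so $J(\hat q)>0$.

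A $C^2$ extension of $\Phi$ therefore has a local inverse $\Psi$ with $\Psi(q)=\hat q$. For a small ball $O$ about $q$, the set $O\cap\{\psi<0\}$ is connected, so $j=\Psi$ on it.

Suppose $\hat q\in\mathcal H$. By (c), a causal curve in $\partial^+D$ ends at $\hat q$. Since $v(\hat q)=u(q)$, the function $\psi\circ\Phi$ is strictly increasing along this curve near its end. Points just before $\hat q$ thus belong to $\Psi(O\cap\{\psi<0\})\subset D$, a contradiction. Hence $\hat q\in D$.

By local uniqueness, after shrinking $O$, we have $\Psi(O)\subset D$ and $u=v\circ\Psi$ on $O$. We may also assume that $\psi+|\cdot-q|^2$ increases along causal curves in $O$.

Put $O'=O\cap\{\psi+|\cdot-q|^2<h\}$ with $h>0$ small. A backward causal curve from $O'$ stays in $O'$ until it enters $O\cap\{\psi<0\}$. So $\Omega_1\cup O'$ is a past set. Following such curves also shows that $j=\Psi$ on $\Omega_1\cap O'$. By maximality, $q\in\Omega_1$. This proves the claim.

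Now let $\Sigma=\Omega\setminus\Omega_1$ and
$$F(q)=\{-(\operatorname{tr}A^\mu(u(q))Z)_\mu:\ Z\ge0,\ \operatorname{tr}A^0Z=1\}.$$
If $q\in\Sigma$ and $\xi$ are as in the viability theorem, apply the claim to $\psi=|\cdot-q-\xi|^2-|\xi|^2$. It shows that $A(u(q),-\xi)$ is not positive definite. This is exactly the viability condition.

So from each point of $\Sigma$ a backward causal curve starts within $\Sigma$. Since $\Sigma$ is closed, a maximal such curve is past-inextendible in $\Omega$. It must then reach $t=0$, which $\Sigma$ does not meet. Hence $\Sigma=\emptyset$. ∎

### Proof of Theorem 1(d)

We may take $\theta$ small compared with the gaps in (S). Then $\phi_t>c_*$.

Test $B\ge0$ with an $A^0$-unit eigenvector for $\lambda_-(v)$. Where $\tau_X<0$, this gives
$$(1+C\theta)J\ge|\tau_X|\,(\phi_t-\lambda_-(v)-C\theta),$$
with $C$ depending only on $\mathcal K$. So, whatever the sign of $\tau_X$,
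$$J+(\phi_t-c_*)\tau_X\ge0\quad\text{a.e. on }t=\tau .$$

Fix $t$ and $y$, and follow the path $X\mapsto(\min(t,\tau(X,y)),X,y)$. The last inequality shows that $\phi-c_*t$ is nondecreasing along it. This holds first for almost every $y$, and then for all $y$ by continuity. The function is strictly increasing where the path lies in $D$.

Hence $\phi(t,X_1,y)<\phi(t,X_2,y)$ whenever $X_1<X_2$, both points lie in $\overline D$, and at least one lies in $D$. So $\Phi$ is injective on $D$, and $\Phi(\partial^+D)$ is disjoint from $\Phi(D)$. Part (b) gives the remaining assertion. ∎

### Proof of Theorem 2

Apply Theorem 1, with $T$ to be chosen. By (a), $0\le J\le2+t\partial_x\lambda_0$. So $\tau\le2/c_2$ wherever $\partial_x\lambda_0\le-c_2$.

By (6), $\tau_X\ge-C_1(1+\tau)$, where $C_1$ depends on $K$ and $\Lambda$ but not on $T$. Integrating leftwards over a distance at most $\ell$ gives
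$$\tau\le T_1:=(1+2/c_2)e^{C_1\ell}\quad\text{everywhere}.$$

Choose $T=T_1+1$. Then $\partial^+D$ is the whole top of $D$. Since $\Phi$ is proper, its image is the future boundary of $\Phi(D)$.

Any development in $[0,\infty)\times\mathbb R^d$ restricts to one in $t<T$. By (b), it has no points with $T_1<t<T$. Following causal curves backwards, it has no later points either. Now apply (d). ∎

## 8. The non-degenerate case

**Proposition 9.** In Theorem 1, assume also that $\lambda_-$ is simple on $K$ and that $\|u_0\|_{H^{s+1}_{ul}}\le\Lambda$. Let $c_1\in(0,1)$. Assume that for each $y$ the set $\{x:1+T\partial_x\lambda_0<c_1\}$ is an interval, possibly empty, on which $\partial_x^3\lambda_0\ge c_1$.

If $\varepsilon$ is small, depending also on $c_1$, then $\partial^+D$ is a $C^1$ hypersurface. Locally in $y$ there is a $C^1$ function $X_*(y)$ such that $\mathcal P$, $\mathcal S$ and $\mathcal H$ are the parts of $\partial^+D$ where $X=X_*$, $X\ge X_*$ and $X<X_*$, respectively. Both $\mathcal S$ and $\mathcal H$ are $C^2$, and $\mathcal H$ is the characteristic hypersurface of the slowest family issuing from $\mathcal P$. For smooth data, all three sets are smooth.

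*Proof.* By Proposition 8 and interpolation, $f$ extends to $[0,3T]\times\mathbb R^d$ with $f-\bar f=o(1)$ in $C^3$. The extension is smooth if the data are.

Fix $y_0$ over which $\partial^+D$ has a point. Rays have bounded displacement, so we may work over a ball about $y_0$ of fixed large radius. There $f$ is $o(1)$-close in $C^3$ to the $y$-independent function $\bar f(t,X,y_0)$. In particular,
$$J=1+t\,n(X)+o(1)\ \text{ in }C^2,\qquad n=\partial_x\lambda_0(\cdot,y_0).$$
By Theorem 1(c), $1+T\min n\le o(1)$.

*The zero set of $J$.* Let $I$ be the compact interval $\{1+Tn\le c_1/2\}$, and let $T_2=(1+c_1/4)T$. For $t\le T_2$, $J$ is positive off $I$. Over $I$, it vanishes exactly on a graph $t=t_*(X,y)$, with $t_*=-1/n+o(1)$ in $C^2$.

Since $(-1/n)''\ge n''/n^2$ on $I$, the function $t_*$ is uniformly convex in $X$. It has an interior minimum at a point $X_*(y)$, and $\nabla X_*=o(1)$.

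*The characteristic surface.* The function $\Theta$ is smooth for small $p$ and $\phi_y$, because $\lambda_-$ is simple. Let $H=\chi(t)J\Theta(\omega,p)$. Here $0\le\chi\le1$ is smooth, equals $1$ for $t\le T$, and vanishes for $t\ge T_2$.

Solve $\tau^\natural_X+H(\tau^\natural,X,y,\tau_y^\natural)=0$ by characteristics, starting from the value and gradient of $t_*$ on $X=X_*$. The characteristic equations are
$$\dot X=-1,\qquad\dot y=-H_p,\qquad\dot t=H-p\cdot H_p,\qquad\dot p=H_y+pH_t .$$

The first and second derivatives of $H$ that involve $y$ are $o(1)$. So are the initial value of $p$ and the initial $y$-derivatives of $(X,t,p)$. By Gronwall's inequality, on a neighbourhood of $0\le\sigma\le\ell_0+1$, we have $p=o(1)$, and the map from initial to current $y$ at fixed $X$ has derivative $\mathrm{Id}+o(1)$. Hence the characteristics define a $C^2$ solution $\tau^\natural$.

Along them, $\dot J=-J_X+O(J)$. Since $J=J_X=0<J_{XX}$ initially, $J>0$ for small $\sigma>0$. At a later zero we would have $X<X_*(y)$, hence $J_X<0$ and $\dot J>0$, which is impossible. So $J$ stays positive.

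While $t\le T$, the characteristics are rays with $Z=ee^T$, where $e$ is the minimizer defining $\Theta$. They therefore pass $t=T$ within length $\ell_0+1$.

*Identification.* Set $\tau^\natural=t_*$ for $X\ge X_*$ in $I$. The resulting function is $C^1$, and it exceeds $T$ at both ends of its range in $X$.

Each point of its graph below $T$ ends a ray from $\{J=0\}$. By Lemma 5, $\tau\le\tau^\natural$.

Conversely, the matrix $B$ formed with $\tau^\natural$ is nonnegative on the graph of $\tau^\natural$, by (6). Along any ray in $\overline D$ it follows that
$$\frac d{d\sigma}(\tau^\natural-t)\le C|\tau^\natural-t| .$$
Every point of $\partial^+D$ ends such a ray starting in $\mathcal S\subset\{t\ge\tau^\natural\}$. By Gronwall's inequality, that point lies in $\{t\ge\tau^\natural\}$.

Thus $\partial^+D$ is exactly the part of the graph of $\tau^\natural$ below $T$, and the assertions follow. ∎

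**The data of [SV].** Let $\epsilon$ be their small parameter, and let $\alpha=(\gamma-1)/2$, where $\gamma$ is the adiabatic exponent. Rescale $t-\mathsf t_{\rm in}$, $x_1$ and $x_2$ by $1/\epsilon$. Their final time becomes $T=\frac{51}{50}\cdot\frac2{1+\alpha}$.

Their assumptions (ii) and (iii), with the one-dimensional Sobolev inequality in $x_2$, bound the rescaled data in $H^6_{ul}$ uniformly in $\epsilon$. The same assumptions place the data in $\mathcal D(K,\Lambda,C\epsilon)$.

In their notation, $1+T\partial_x\lambda_0=1+\frac{51}{50}\mathsf D_1w_0+O(\epsilon)$. Their assumptions (vi) and (viii) make $\{\mathsf D_1w_0<-1/3\}$ an interval on which $\mathsf D_1^3w_0\ge1/3$. So Proposition 9 applies.

Condition (S) holds when $\alpha(\kappa_0-5/3)>5/3$. This follows from the lower bound on $\kappa_0$ in their upstream theorem. For their data we therefore obtain the unique MGHD in the slab, up to the exact Cauchy horizon, with a single threshold for $\epsilon$.
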